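# A doubly exponential law for the mass of eigenstates of quantum cat maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Semiclassical measures of quantum cat maps on $\mathbb T^2$ are known to have full support. We show that the least mass they can give to a ball of radius $r$ is $\exp(-\exp(r^{-2+o(1)}))$. The lower bound holds for every eigenstate, also on balls shrinking at a logarithmic rate. A doubly exponential lower bound holds in all dimensions, for every matrix whose powers are irreducible. We also construct a semiclassical measure on $\mathbb T^2$ that is singular with respect to Lebesgue measure.

## 1. Introduction

### Setting

Let $d$ be even and $A\in \mathrm{Sp}(d,\mathbb Z)$. Let $\omega$ be the standard symplectic form, $e(t)=e^{2\pi it}$, and $e_k(z)=e(\omega(k,z))$. We expand functions on $\mathbb T^d$ as $f=\sum_{k\in\mathbb Z^d}\hat f(k)e_k$.

The quantum cat map is a unitary operator $M$ on a Hilbert space $\mathcal H_N$ of dimension $N^{d/2}$. This space carries unitaries $T_k$, $k\in\mathbb Z^d$, with
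$$T_kT_m=e\big(\omega(k,m)/2N\big)T_{k+m},\qquad MT_kM^{-1}=T_{Ak}.\tag{1}$$
The Weyl quantization is $\mathrm{Op}(f)=\sum\hat f(k)T_k$. The Husimi measure of $u\in\mathcal H_N$ is the positive measure $\mu_u$ with $\int e_k\,d\mu_u=e^{-\pi|k|^2/2N}\langle T_ku,u\rangle$; see [BDB]. A *semiclassical measure* is a weak limit, as $N\to\infty$, of Husimi measures of normalized eigenvectors of $M$. Put
$$\Delta(u)=\min_{|\zeta|=1}\|(M-\zeta)u\|.$$

The *planar setting* is that of Schwartz [S]. Here $d=2$, the matrix $A$ is hyperbolic with $a_{11}a_{12}$ and $a_{21}a_{22}$ even, and
$$\mathcal H_N=\ell^2(\mathbb Z/N),\qquad (T_ku)(j)=e\big(k_2(j-k_1/2)/N\big)\,u(j-k_1).$$

In general dimension we use two hypotheses, both of which hold in the planar setting.

* **(H)** The characteristic polynomial of $A^m$ is irreducible over $\mathbb Q$ for every $m\ge1$.
* **(H+)** In addition, $A$ has only one eigenvalue of maximal modulus.

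### Previous results

Schwartz [S], following Dyatlov and Jin [DJ1], proved in the planar setting that for smooth $a\not\equiv0$ and $N\ge N(a)$,
$$\|u\|\le C(a)\big(\|\mathrm{Op}(a)u\|+\Delta(u)\log N\big).\tag{2}$$
Hence semiclassical measures have full support. Dyatlov and Jézéquel [DJe] proved (2) under (H+), and Kim [K] proved full support under (H).

These theorems concern fixed sets and give no explicit constants. They rest on the fractal uncertainty principles of Bourgain–Dyatlov [BD] and Cohen [Co]. The explicit exponents obtained for those principles in [JZ, JZZ] are triply exponentially small in terms of the porosity.

For shrinking sets in the plane, Han [Ha] proved equidistribution of *almost all* eigenstates at scales $(\log N)^{-\alpha}$, with $\alpha<1/2$ in phase space and $\alpha<1$ in position space. His results for all eigenstates require arithmetic conditions on $N$ or on the eigenbasis. In the opposite direction, Faure, Nonnenmacher and De Bièvre [FND] constructed semiclassical measures other than Lebesgue measure. Their examples dominate $\frac12\mathrm{Leb}$, so they give every ball at least half its area.

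### New results

Constants $C,c>0$ depend only on $A$ unless stated otherwise.

**Theorem 1.** (a) Assume (H). There is $C$ such that the following holds with $W(r)=r^{-C}$, and with
$$W(r)=Cr^{-d}\log(1/r)\quad\text{under (H+)}.$$
For every closed ball $B\subset\mathbb T^d$ of radius $r\le 1/2$, every $N\ge e^{W(r)}$ and every $u\in\mathcal H_N$,
$$\|u\|^2\le \exp\big(e^{W(r)}\big)\Big(\mu_u(B)+\Delta(u)^2\log^2N\Big).\tag{3}$$
In particular, $\mu(B)\ge\exp(-e^{W(r)})$ for every semiclassical measure $\mu$.

(b) In the planar setting, let $I\subset\mathbb T$ be an interval of length $r\le1/2$, and let $W(r)=Cr^{-1}\log(1/r)$. For $N\ge e^{W(r)}$, (3) holds with $\sum_{j/N\in I}|u(j)|^2$ in place of $\mu_u(B)$.

If $|a|\ge1$ on $B$, then $\mu_u(B)\le\|\mathrm{Op}(a)u\|^2+O_a(N^{-1})\|u\|^2$. So (3) gives (2) with an explicit constant, for all $A$ satisfying (H). The double exponential cannot be avoided.

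**Theorem 2.** In the planar setting there is $c>0$ with the following properties.

(a) For every closed ball $B$ of radius $r\le c$, some semiclassical measure has $\mu(B)\le\exp(-e^{c/r^2})$. For every closed interval $I$ of length $r\le c$, some semiclassical measure has $\mu(I\times\mathbb T)\le\exp(-e^{c/r})$.

(b) For infinitely many $N$ and every interval of length $c/\log N$, some eigenvector of $M$ vanishes on that interval.

Thus, in the planar setting, for all balls $B$ of small radius $r$,
$$c\,r^{-2}\ \le\ \log\log\frac1{\inf_\mu\mu(B)}\ \le\ C\,r^{-2}\log\frac1r .$$
Also, for every large $N$, no eigenvector vanishes on an interval of length $C\log\log N/\log N$. By Theorem 2(b), which is a simple dimension count, this is optimal up to the factor $\log\log N$. I do not remove these logarithmic gaps, and I do not claim sharpness for $d>2$.

Finally, open sets cannot be replaced by sets of positive measure.

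**Theorem 3.** In the planar setting there is a semiclassical measure that is singular with respect to Lebesgue measure.

### Method

Theorem 1 uses no fractal uncertainty principle. The operator $T_k$ is a Fourier mode at time $0$ and a macroscopic translation at the Ehrenfest time. Suppose a state avoids $B$ shortly before the Ehrenfest time. Once it is localized at the Ehrenfest time, it involves only a sparse set of modes. An interpolation theorem then recovers it from its restriction to $B$ at time $0$.

The use of porosity comes from [DJ1, S, DJe, K]. Combining porosity on lines with Hörmander's $\bar\partial$ estimate is an idea from [Co], though our weights are different. Theorem 2 combines the short periods of [BoD, FND] with a dimension count for spin chains from [MFG]. It was suggested by the product constructions for baker's maps in [AN, DJ2].

## 2. Quantization

Put $[f]_p=\sum_k(1+|k|)^p|\hat f(k)|$. Then $\|\mathrm{Op}(f)\|\le[f]_0$, and (1) gives
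$$\mathrm{Op}(f)M=M\,\mathrm{Op}(f\circ A),\qquad \mathrm{Op}(f)T_k=T_k\,\mathrm{Op}\big(f(\cdot+k/N)\big).\tag{4}$$

**Lemma 2.1.** If $f,g\in C^\infty(\mathbb T^d)$ and $fg=0$, then $\|\mathrm{Op}(f)\mathrm{Op}(g)\|\le(\pi/N)^p[f]_p[g]_p$ for every integer $p\ge1$.

*Proof.* The product is $\sum\hat f(k)\hat g(m)e(\omega(k,m)/2N)T_{k+m}$. Replace the exponential by its Taylor polynomial of degree $p-1$, with error at most $(\pi|k||m|/N)^p$. Each Taylor term quantizes a linear combination of products $\partial^\alpha f\,\partial^\beta g$, and these vanish. ∎

Fix a radial Gevrey function $\varphi\ge0$, supported in the open unit ball of $\mathbb R^d$, with $\int\varphi=1$ and $|\hat\varphi(\xi)|\le Ce^{-\sqrt{|\xi|}}$. For $0<\delta\le1$, let $\varphi_\delta$ be the periodization of $\delta^{-d}\varphi(\cdot/\delta)$. Since $e^{-\sqrt t}\le(2m)!\,t^{-m}$,
$$[\varphi_\delta]_p\le\big(C(p+d+1)^2/\delta\big)^{p+d+1}.\tag{5}$$

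## 3. Porosity

We assume (H) in §§3–5. The eigenvalues $\lambda_1,\dots,\lambda_d$ of $A$ are then distinct algebraic units, and no ratio of two of them is a root of unity. By Kronecker's theorem the spectral radius $\Lambda$ exceeds $1$.

Let $E\subset\mathbb R^d$ be the invariant subspace belonging to the eigenvalues of modulus $\Lambda$, and let $\Pi$ be the spectral projection onto $E$. Thus (H+) means $\dim E=1$. For some $\beta\in(0,1)$, all $y\in E$ and all $t\ge0$,
$$|A^ty|\asymp\Lambda^t|y|,\qquad \|A^t(1-\Pi)\|\le C\Lambda^{(1-\beta)t},\qquad\|A^{-t}\|\le C\Lambda^t.\tag{6}$$

Choose Galois conjugate eigenvectors $v_i$ with algebraic integer entries. For $k\in\mathbb Z^d\setminus\{0\}$, the product $\prod_i(k\cdot v_i)$ is a nonzero integer. This fact, and the same fact for $A^{\mathsf T}$, give
$$|k\cdot v_i|\ge c|k|^{1-d},\qquad |\Pi k|\ge c|k|^{1-d}.\tag{7}$$

The next lemma is needed only when $\dim E>1$.

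**Lemma 3.1.** For every $H\ge2$ and every unit vector $\theta\in\mathbb R^d$, there is $0\le j\le C\log H$ such that $|k\cdot A^j\theta|\ge H^{-C}$ for all $k\in\mathbb Z^d$ with $0<|k|\le H$.

*Proof.* We prove the following by induction on the size of a nonempty set $S\subset\{1,\dots,d\}$. For every sequence of integer vectors with $0<|k_j|\le H$, and every $\alpha\in\mathbb C^S$,
$$\max_{0\le j\le C\log H}\Big|\sum_{i\in S}\alpha_i\lambda_i^j\,(k_j\cdot v_i)\Big|\ge H^{-C}|\alpha|.\tag{8}$$
The lemma follows by writing $\theta=\sum\alpha_iv_i$ and choosing $k_j$ to minimize $|k\cdot A^j\theta|$.

It suffices to show that the vectors $X_j=(\lambda_i^j\,k_j\cdot v_i)_{i\in S}$, $0\le j\le C\log H$, span $\mathbb C^S$. Indeed, a nonzero maximal minor is an algebraic integer of bounded degree whose conjugates have modulus at most $H^C$. Its modulus is therefore at least $H^{-C}$, and Cramer's rule gives (8).

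Spanning is clear if $|S|=1$. Let $|S|\ge2$. Spanning is preserved by Galois conjugation, so by Kronecker's theorem we may assume that the moduli $|\lambda_i|$, $i\in S$, are not all equal. Let $S'$ consist of the indices of largest modulus $\rho'$. Let $S''=S\setminus S'$, with largest modulus $\rho''<\rho'$.

Suppose $\alpha=(\alpha',\alpha'')$ annihilates $X_j$ for $0\le j\le j_0+C\log H$. The inductive hypothesis for $S''$ gives $|\alpha''|\le H^C|\alpha'|$. The hypothesis for $S'$, applied to $(k_{j_0+j})_j$ and the coefficients $\alpha_i\lambda_i^{j_0}$, gives
$$|\alpha'|\le H^C(\rho''/\rho')^{j_0}|\alpha''|.$$
If $j_0$ is a large multiple of $\log H$, this forces $\alpha=0$. ∎

Let $0<r\le1/10$, and let $Z(r)$ denote the open $r$-neighbourhood of a set $Z\subset\mathbb T^d$. We treat three cases:

* **(A)** $Z$ is a point and (H+) holds;
* **(B)** $Z=\{x_0\}\times\mathbb T$, in the planar setting;
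* **(C)** $Z$ is a point and only (H) is assumed.

Let $t_N=\lfloor\log N/\log\Lambda\rfloor$. Given $R\le N$ and $z\in\mathbb T^d$, put $J=\lfloor\log R/\log\Lambda\rfloor$ and
$$z_j(y)=A^{-j}\big(z-A^{t_N}y/N\big),\qquad Y_z=\{y\in E:\ z_j(y)\notin Z(r/2)\text{ for }0\le j\le J\}.$$

Call $Y\subset E$ *$(\nu,R)$-porous* if, for $1\le s\le\sqrt R$, every segment in $E$ of length $s/\nu$ contains a point at distance at least $s$ from $Y$.

**Lemma 3.2.** There is $\nu\in(0,r]$ such that every $Y_z$ is $(\nu,R)$-porous whenever $N\ge R\ge\nu^{-2}$. One can take $\nu\ge cr^d$ in case (A), $\nu\ge cr$ in case (B), and $\nu\ge r^C$ in case (C).

*Proof.* We first find $\ell\ge1$ and an integer $i_0\ge0$ with this property: every segment parallel to $E$ of length at least $\ell$ has an image under some $A^i$, $0\le i\le i_0$, that meets $Z(r/4)$. In case (B), take $i_0=0$ and $\ell=C$.

For the other cases we use the transference theorem [Ca, Ch. XI]. It says that if $K$ is a symmetric convex body and the dilated polar body $C_dK^\circ$ contains no nonzero integer point, then $K+\mathbb Z^d=\mathbb R^d$. Apply it to $K=[-\frac12,\frac12]\theta+\overline B(0,r/5)$. It follows that every translate of $[0,1]\theta$ meets $Z(r/4)$, provided $|k\cdot\theta|\ge C$ for all integer vectors with $0<|k|\le C/r$.

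In case (A), (7) now allows $i_0=0$ and $\ell=Cr^{1-d}$. In case (C), Lemma 3.1 allows $i_0\le C\log(1/r)$ and $\ell=r^{-C}$.

By (6), the affine map $z_j$ multiplies lengths in $E$ by factors between $C_*^{-1}\Lambda^{-j}$ and $C_*\Lambda^{-j}$, where $C_*\ge1$. Set
$$\nu=r/(4C_*^2\Lambda^{i_0+1}\ell).$$
Given $s\in[1,\sqrt R]$, let $j$ be the least integer with $C_*\Lambda^{i_0-j}s\le r/4$. Then $j\ge i_0$ and $\Lambda^j\le s/(C_*\ell\nu)\le R$, so $j\le J$.

A segment of length $s/\nu$ is mapped by $z_j$ to one of length at least $\ell$. So it contains a point $y_0$ with $z_{j-i}(y_0)\in Z(r/4)$ for some $0\le i\le i_0$. If $|y-y_0|<s$, then $z_{j-i}(y)\in Z(r/2)$, so $y\notin Y_z$. ∎

## 4. Interpolation

Let $\kappa=1$ if $\dim E=1$, and $\kappa=3$ otherwise. For $0<\nu\le r\le1/10$, put
$$R=\big\lceil\exp\big(C_0\nu^{-\kappa}\log(1/\nu)\big)\big\rceil,\tag{9}$$
where $C_0=C_0(A)$ is large. The unnamed constants in this section and in Proposition 5.1 do not depend on $C_0$. We use freely that $R\ge\nu^{-C_0}\ge10^{C_0}$.

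**Proposition 4.1.** Let $Y\subset E$ be $(\nu,R)$-porous with $0\in Y$, and let
$$\Sigma=\{k\in\mathbb Z^d:|k|\le R,\ \Pi k\in Y\}.$$
There is $\psi\in C^\infty(\mathbb T^d)$, supported in $B(0,r)$, with $\hat\psi(0)=1$, $\hat\psi=0$ on $\Sigma\setminus\{0\}$, and
$$[\psi]_0\le e^R,\qquad[\psi]_R\le R^{CR},\qquad\sum_{|k|>R}|\hat\psi(k)|\le e^{-\sqrt R}.$$

We start with a standard consequence of Hörmander's theorem. We write psh for plurisubharmonic.

**Lemma 4.2.** Let $\Gamma\subset\mathbb C^d$ be a finite $3$-separated set containing $0$, and let $0<c_0\le1$. Let $\Phi\ge0$ be psh on $\mathbb C^d$, and suppose $\Phi-c_0|\zeta|^2$ is psh on $B(\sigma,c_0)$ for each $\sigma\in\Gamma$. Then there is an entire function $F$ with $F(0)=1$, $F=0$ on $\Gamma\setminus\{0\}$, and
$$|F(\zeta)|\le C(1+|\zeta|)^2\exp\Big(C\sup_{B(\zeta,1)}\Phi\Big),\qquad C=C(d,c_0).$$

*Proof.* Take a smooth cutoff $0\le\chi_0\le1$, supported in $B(0,c_0)$ and equal to $1$ near $0$. Put $g=2d\,\chi_0\log|\zeta|\le0$. For a large constant $C'$, the function
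$$\Psi=C'\Phi+\sum_{\sigma\in\Gamma}g(\cdot-\sigma)$$
is psh. By [Hö, Theorem 4.4.2], there is $v$ with $\bar\partial v=\bar\partial\chi_0$ and
$$\int|v|^2e^{-\Psi}(1+|\zeta|^2)^{-2}\le\int|\bar\partial\chi_0|^2e^{-\Psi}\le C.$$
Then $F=\chi_0-v$ is entire, so $v$ is continuous. Since $e^{-\Psi}$ is not integrable near any $\sigma\in\Gamma$, $v$ vanishes on $\Gamma$. The bound follows from $\Psi\le C'\Phi$ and the mean value inequality for $F$ on $B(\zeta,1)$. ∎

*Proof of Proposition 4.1.* Steps 1–3 construct an entire function $Q$ with $Q(0)=1$, $Q=0$ on $\Sigma\setminus\{0\}$, and
$$|Q(\zeta)|\le(R+|\zeta|)^De^{r|\mathrm{Im}\,\zeta|},\qquad D=CR^{1-\nu/d}.\tag{10}$$

**Step 1: rescaling.** For $1\le K\le R^{1/d}$ and a large constant $C_1>\|\Pi\|$, let
$$\mathcal L=C_1\big(K^{d-1}\Pi+K^{-1}(1-\Pi)\big).$$
If $|\mathcal Lk|<3$, then $|k|\le K$ and $|\Pi k|\le CK^{1-d}/C_1$. For integer $k$, (7) forces $k=0$. So $\Gamma=\mathcal L\Sigma$ is $3$-separated. Also $\|\mathcal L\|\le CR$.

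We will choose $K$ and $\Phi$, apply Lemma 4.2, and set $Q=F\circ\mathcal L$.

**Step 2: the weight when $\dim E=1$.** Let $m(s)$ be the length of the open $s$-neighbourhood of the finite set $\Pi\Sigma$ in $E$. For $1\le s\le\sqrt R$, porosity shows that each component of this neighbourhood has length at most $s/\nu$. The function $m$ is piecewise linear, and its slope is twice the number of components. Hence $m'(s)\ge2\nu m(s)/s$, and
$$m(1)\le R^{-\nu}m(\sqrt R)\le CR^{1-\nu}.$$

Fix real linear coordinates $l_1,\dots,l_d$ such that $l_1=l_1\circ\Pi$ and $l_2,\dots,l_d$ vanish on $E$. Take $K=R^{\nu/d}$, so that
$$K^{d-1}R^{1-\nu}=R/K=R^{1-\nu/d}.$$
Then each set $l_i(\Gamma)$ lies within distance $1$ of a set $G_i\subset[-CR^2,CR^2]$ with at most $CR^{1-\nu/d}$ points. Put
$$\Phi(\zeta)=\sum_{i=1}^d\sum_{a\in G_i}\log\big(1+|l_i(\zeta)-a|^2\big).$$
This function is nonnegative and psh. On the unit balls around $\Gamma$, its Levi form is at least $c\sum_i|l_i|^2$. Moreover,
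$$\sup_{B(\mathcal L\zeta,1)}\Phi\le CR^{1-\nu/d}\log(R+|\zeta|).$$
Lemma 4.2 gives (10).

**Step 3: the weight when $\dim E>1$.** Write points of the complexification of $E$ as $w=x+iy$, and extend the dot product bilinearly. For $a\in E$ and $1\le s\le\sqrt R/3$, let
$$h=h_{a,s}(w)=\Big|\mathrm{Im}\sqrt{(w-a)\cdot(w-a)-s^2}\Big|.$$
This is psh because $|\mathrm{Im}\sqrt{\cdot}\,|$ is subharmonic on $\mathbb C$. With $X=x-a$, squaring gives $h^2(h^2+|X|^2-|y|^2-s^2)=(X\cdot y)^2$. Therefore
$$(h^2+|X|^2)(h^2-|y|^2)\le s^2h^2,$$
with equality if $X$ is parallel to $y$. We deduce three facts.

* Always $h^2\le|y|^2+s^2$.
* If $|X|\ge2s$, then $h\le2|y|$.
* If $0<|y|\le s$, $X$ is parallel to $y$, and $|X|\le3s/\nu$, then $h^2\ge(1+\nu^2/11)|y|^2$.

Let $h_s$ be the upper semicontinuous regularization of $\sup\{h_{a,s}:\mathrm{dist}(a,Y)\ge3s\}$. It is psh. By porosity, the segment of length $3s/\nu$ starting at $x$ in direction $y$ contains such a point $a$. So, with $\gamma=\nu^2/25$,
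$$0\le h_s\le|y|+s,\qquad h_s\ge(1+\gamma)|y|\ \text{ if }|y|\le s,\qquad h_s\le2|y|\ \text{ if }\mathrm{dist}(x,Y)<1 .$$

We now glue the scales. Let $s_j=(6/\gamma)^j$ and $\tau=(1+\gamma/2)^{-1}$, and let $j_*$ be maximal with $3s_{j_*}\le\sqrt R$. Define
$$U(w)=\max\big\{\tau^jh_{s_j}(w):\ 0\le j\le j_*,\ \text{with } j=j_*\text{ or }|y|<s_{j+1}\big\}.$$
For $j<j_*$ and $s_{j+1}/2\le|y|<s_{j+1}$,
$$h_{s_j}\le(1+\gamma/3)|y|\le\tau(1+\gamma)|y|\le\tau h_{s_{j+1}}.$$
Thus each term is dominated by the next before it is dropped, and $U$ is psh. With $\varepsilon=\tau^{j_*}$ we have
$$0\le U\le\varepsilon|y|+\sqrt R,\qquad |y|\le U\le2|y|\quad\text{if }|y|\le1\text{ and }\mathrm{dist}(x,Y)<1.$$
By (9) with $\kappa=3$, $\varepsilon\le e^{1-cC_0/\nu}$.

Put $b=C_1K^{d-1}$, and define a psh function on $\mathbb C^d$ by
$$V(\zeta)=b\,U(\Pi\zeta/b)+|\mathrm{Im}\,(1-\Pi)\zeta|.$$
If $\sigma\in\Gamma$, then $\Pi\sigma/b\in Y$. Hence $|\mathrm{Im}\,\zeta|\le V\le C|\mathrm{Im}\,\zeta|$ on $B(\sigma,1)$.

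Let $\Phi=V$ outside these balls. On $B(\sigma,1)$ let $\Phi=\max(V,q_\sigma)$, where
$$q_\sigma=\tfrac18+\tfrac12|\mathrm{Im}\,\zeta|^2-\tfrac14|\mathrm{Re}\,\zeta-\sigma|^2.$$
Near the boundary sphere, $q_\sigma<|\mathrm{Im}\,\zeta|$, so $\Phi$ is psh. On a ball of fixed radius around $\sigma$ we have $\Phi=q_\sigma$, and $q_\sigma-\frac18|\zeta|^2$ is pluriharmonic. So Lemma 4.2 applies with $c_0=c_0(A)$. Since $0\le\Phi\le V+1$, it gives
$$|Q(\zeta)|\le C(1+CR|\zeta|)^2\exp\Big(CK^{d-1}\sqrt R+C(\varepsilon K^{d-1}+K^{-1})|\mathrm{Im}\,\zeta|\Big).$$
Choose $K=C_2/r$ with $C_2$ large, and then take $C_0$ large. The coefficient of $|\mathrm{Im}\,\zeta|$ is then at most $r$, and $K^{d-1}\le R^{1/4}$. This proves (10).

**Step 4: smoothing.** Let $q=\lfloor c_1rR\rfloor$ and
$$\hat\psi(k)=Q(k)\,\hat\varphi(rk/2q)^q.$$
By (10) and the Paley–Wiener–Schwartz theorem, $\psi$ is the periodization of a smooth function supported in the ball of radius $r/2\pi+r/2<r$. It has the required coefficients on $\Sigma$.

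For small $c_1$ we have $|\hat\varphi(rk/2q)|\le\min(1,R/(e|k|))$. By (9),
$$\frac{D\log(2R)}{q}\le C\nu^{-1}R^{-\nu/d}\log R\le C\nu^{-2}R^{-\nu/2d}\le\frac14 .$$
For $|k|>R$ we get $|\hat\psi(k)|\le(2R)^De^{-q}(R/|k|)^{q-D}$. These terms sum to at most $CR^de^{-3q/4}\le e^{-\sqrt R}$. It follows that $[\psi]_0\le CR^d(2R)^D+1\le e^R$. Finally, $D\le R$ and (5) give $[\psi]_R\le R^D[\varphi_{r/2q}]_{2R}\le R^{CR}$. ∎

## 5. Proof of Theorem 1

Take $\nu$ from Lemma 3.2 and $R$ from (9).

**Proposition 5.1.** Let $N\ge R^{C_3}$, with $C_3=C_3(A)$ large. Let $\chi\in C^\infty(\mathbb T^d)$ equal $1$ on $Z(r)$ and satisfy $[\chi]_R\le R^{5R}$. Then every $u\in\mathcal H_N$ satisfies
$$\|u\|\le e^{2R}\eta,\qquad\text{where }\ \eta=\max_{0\le t\le t_N}\|\mathrm{Op}(\chi)M^tu\|.$$

*Proof.* Let $b_z=\varphi_{R^{-2}}(\cdot-z)$. By (5) and (6), for $0\le j\le J$,
$$[b_z\circ A^j]_0\le R^C,\qquad [b_z\circ A^j]_R\le R^{CR}.$$
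Let $f$ be one of these functions, or a translate of a function $\psi$ from Proposition 4.1. Suppose $f$ is supported in $Z(r)$. Apply Lemma 2.1 with $g=1-\chi$ and $p=R$. For $C_3$ large we obtain
$$\|\mathrm{Op}(f)M^tu\|\le[f]_0\,\eta+e^{-2R}\|u\|\qquad(0\le t\le t_N).\tag{11}$$

Fix $z$ and put $S_z=\mathrm{Op}(b_z)M^{t_N}$, so that $\|S_z\|\le R^C$. Let $k\in\mathbb Z^d$ with $|k|\le R$, and put $z'=z-A^{t_N}k/N$. By (4), for $0\le j\le J$,
$$\|S_zT_ku\|=\|\mathrm{Op}(b_{z'})M^{t_N}u\|=\|\mathrm{Op}(b_{z'}\circ A^j)M^{t_N-j}u\|.$$
By (6), the support of $b_{z'}\circ A^j$ lies within distance $C/R+CRN^{-\beta}<r/2$ of $z_j(\Pi k)$. If $\Pi k\notin Y_z$, this support lies in $Z(r)$ for some $j$. So (11) gives
$$\|S_zT_ku\|\le R^C\eta+e^{-2R}\|u\|\qquad(|k|\le R,\ \Pi k\notin Y_z).\tag{12}$$

We claim that
$$\|S_zu\|\le\tfrac12e^{2R}\eta+\tfrac12\|u\|.\tag{13}$$
If $0\notin Y_z$, this follows from (12) with $k=0$. Otherwise take $\Sigma$ and $\psi$ from Proposition 4.1 for $Y=Y_z$, and translate $\psi$ so that it is supported in $Z(r)$. Translation preserves the other stated properties of $\psi$. Then
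$$S_zu=S_z\mathrm{Op}(\psi)u-\sum_{k\notin\Sigma}\hat\psi(k)S_zT_ku .$$
Use (11) for the first term, (12) for $|k|\le R$, and the tail bound for $|k|>R$. This gives
$$\|S_zu\|\le 2R^Ce^R\eta+\big(R^Ce^{-2R}+e^{-R}+R^Ce^{-\sqrt R}\big)\|u\|,$$
which implies (13).

Finally, $\int_{\mathbb T^d}b_z\,dz=1$, so $\int S_zu\,dz=M^{t_N}u$. Integrating (13) in $z$ proves the proposition. ∎

*Proof of Theorem 1.* After dividing $r$ by $10$, we may assume that the ball $B$, or the strip $I\times\mathbb T$, contains $Z(4r)$. Let $g=1_{Z(3r)}*\varphi_r$. Then $1_{Z(2r)}\le g\le1_{Z(4r)}$, and (5) gives $[g]_0\le R$ and $[g]_R\le R^{5R}$.

For (b), take $\chi=g$. It depends only on the position variable, so $\mathrm{Op}(\chi)$ is multiplication by $g(j/N)$. Hence $\|\mathrm{Op}(\chi)u\|^2\le\sum_{j/N\in I}|u(j)|^2$.

For (a), let $G=(2N)^{d/2}e^{-2\pi N|z|^2}dz$ on $\mathbb R^d$, and let $G'$ be its normalized restriction to $B(0,r)$. Take $\chi=g*G'$. It equals $1$ on $Z(r)$, and $[\chi]_p\le[g]_p$.

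The operator $P=\mathrm{Op}(g*G)$ satisfies $\langle Pv,v\rangle=\int g\,d\mu_v$ for all $v$. So $0\le P\le1$ and $\|Pu\|^2\le\langle Pu,u\rangle\le\mu_u(B)$. Also
$$\|\mathrm{Op}(\chi)-P\|\le[g]_0\|G-G'\|_{TV}\le CRe^{-Nr^2}\le e^{-3R}.$$

In both cases $\eta\le\|\mathrm{Op}(\chi)u\|+Rt_N\Delta(u)$, because $\|(M^t-\zeta^t)u\|\le t\|(M-\zeta)u\|$ for $|\zeta|=1$. Insert this into Proposition 5.1, absorb the error term and square. We obtain (3) with constant $e^{5R}$, for $N\ge R^{C_3}$.

So any $W\ge C\log R$ works. Lemma 3.2 and (9) give the three stated forms of $W$. The bound for semiclassical measures follows because $B$ is closed. ∎

## 6. Proofs of Theorems 2 and 3

We now work in the planar setting. Let $\lambda$ be the eigenvalue with $|\lambda|=\Lambda$. Write $k=k^++k^-$ for the unstable and stable components. By (7) for $A^{\pm1}$, nonzero integer vectors satisfy $|k^\pm|\ge c/|k|$.

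### 6.1. Short periods

For odd $L\ge1$, let $N=(\lambda^L-\lambda^{-L})/(\lambda-\lambda^{-1})$. This is a positive integer comparable to $\Lambda^L$, and
$$A^L-A^{-L}=N(A-A^{-1})=N(2A-\mathrm{tr}\,A).$$
The trace is even [S, §2.1], so $A^{2L}\equiv 1\pmod{2N}$. The operators $T_k$ depend only on $k$ modulo $2N$ and act irreducibly. Hence $M^{2L}$ is a scalar.

Some eigenspace of $M$ therefore has dimension at least $N/2L$. For large $L$, an interval of length $c/\log N$ contains fewer than $N/2L$ points $j/N$. **This proves Theorem 2(b).**

Define a homomorphism $\vartheta:\mathbb Z^2\to\mathbb T^2$, commuting with $A$, by
$$\vartheta(k)=(\lambda-\lambda^{-1})k^+\equiv(\lambda-\lambda^{-1})k^-\pmod{\mathbb Z^2}.$$
The two expressions differ by the integer vector $(A-A^{-1})k$. For $k\ne0$,
$$c/|k|\le\mathrm{dist}(\vartheta(k),0)\le C\min(|k^+|,|k^-|),\qquad A^Lk/N=\vartheta(k)+O(|k|N^{-2}).\tag{14}$$
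Only the first inequality needs proof. Let $w$ be the integer point nearest to $(\lambda-\lambda^{-1})k^+$. If $w=0$, use $|k^+|\ge c/|k|$. Otherwise use $|w^-|\ge c/|w|\ge c'/|k|$.

**Lemma 6.1.** For a sequence of integers $n\to\infty$, let $(c_k)=(c_k^{(n)})$ be unit vectors in $\ell^2(\mathbb Z^2)$ supported in $|k|\le C'\Lambda^n$, with $C'$ independent of $n$. Suppose the probability measures
$$\rho_n=\frac1{4n}\sum_{-n<t\le n}\Big(\sum_k|c_k|^2\delta_{\vartheta(A^tk)}+\Big|\sum_kc_ke_{A^tk}\Big|^2dz\Big)\tag{15}$$
converge weakly to $\rho$. Then $\rho=\int\mu\,d\mathbb P(\mu)$ for a probability measure $\mathbb P$ supported on semiclassical measures.

*Proof.* Take $L=2n+2\lceil\sqrt n\,\rceil+1$ and the corresponding $N$. Consider the coherent state
$$\phi(j)=(2/N)^{1/4}\sum_{l\in\mathbb Z}e^{-\pi(j+lN)^2/N}.$$
Poisson summation gives
$$\langle T_k\phi,\phi\rangle=\sum_{w\in\mathbb Z^2}\pm e^{-\pi N|k/N-w|^2/2},$$
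with sign $+$ for $w=0$. Let $q,m$ be integer vectors of length $O(\Lambda^n)$. Since $N\asymp\Lambda^{2n+2\sqrt n}$, (14) gives, uniformly,
$$\langle T_m\phi,\phi\rangle=1+o(1),\qquad\langle T_{A^Lq+m}\phi,\phi\rangle=O\big(\exp(-\Lambda^{\sqrt n})\big)\quad\text{if }q\ne0.\tag{16}$$

Let $u=\sum c_kT_{A^Lk}\phi$. Fix $p\in\mathbb Z^2$. For $|t|\le n$, put $m=A^{-t}p$. Each expectation below expands into $O(\Lambda^{4n})$ terms indexed by pairs $(k,k')$, so the terms covered by the second bound in (16) are negligible. By (4) and (14), uniformly in $t$,
$$\langle T_pM^tu,M^tu\rangle=\langle T_mu,u\rangle=\sum_k|c_k|^2e_p(\vartheta(A^tk))+o(1).$$
Similarly, by (1) and $\omega(m,k)/N=o(1)$,
$$\langle T_pM^{t-L}u,M^{t-L}u\rangle=\langle T_{A^Lm}u,u\rangle=\sum_kc_k\overline{c_{k+m}}+o(1)=\int e_p\Big|\sum_kc_ke_{A^tk}\Big|^2dz+o(1).$$
In particular $\|u\|\to1$.

The times $t$ and $t-L$, for $-n<t\le n$, give $4n$ distinct residues modulo $2L=4n+o(n)$. Let $u_j$ be the nonzero components of $u$ in the eigenspaces of $M$. As $M^{2L}$ is scalar, the average of $\langle T_pM^tu,M^tu\rangle$ over a period equals $\sum_j\langle T_pu_j,u_j\rangle$. Therefore $\sum_j\mu_{u_j}\to\rho$ weakly.

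Let $\mathbb P_n$ give weight $\|u_j\|^2$ to the Husimi measure of $u_j/\|u_j\|$. The probability measures on $\mathbb T^2$ form a compact metrizable space, so $\mathbb P_n$ has a subsequential limit $\mathbb P$. Its barycentre is $\rho$. Every point of its support is a limit of atoms of the $\mathbb P_n$, and hence a semiclassical measure. ∎

### 6.2. Digits

For an integer $m\ge1$, let
$$K=\lceil\Lambda^{m/2}\rceil,\qquad\mathcal D=\{k\in\mathbb Z^2:|k|\le c_2K\}.$$
If $c_2=c_2(A)$ is small, then a finite sum $\sum_iA^{im}k_i$ with $k_i\in\mathcal D$ determines its digits $k_i$. Otherwise there would be a relation $\sum_{i\ge0}A^{im}k_i=0$ with $k_0\neq0$ and $|k_i|\le2c_2K$. Taking stable components would give
$$c/(c_2K)\le|k_0^-|\le Cc_2K\Lambda^{-m},$$
which is false for small $c_2$. We fix such a $c_2$, so that $|\mathcal D|\asymp K^2$.

### 6.3. Proof of Theorem 2(a)

Let $Z$ be a point and $\nu=r^2$, or let $Z=\{x_0\}\times\mathbb T$ and $\nu=r$. Take $m=\lfloor c_3/\nu\rfloor$, with $c_3$ small. We then assume $r$ so small that $rK\ge K^{3/4}$.

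**Constraints on two adjacent digits.** For $0\le s<m$, define an injection $\iota_s:\mathcal D^2\to\mathbb Z^2$ by
$$\iota_s(k,k')=A^{-s}(k+A^mk').$$
Its image lies in the parallelogram $|k^+|\le CK\Lambda^{m-s}$, $|k^-|\le CK\Lambda^s$. Tile $\mathbb Z^2$ by $K\times K$ squares. The image meets at most $CK^2$ of them and lies in $|k|\le CK^3$.

Let $\mathcal E\subset\mathbb C^{\mathcal D^2}$ consist of the vectors $\alpha$ that satisfy, for every $s$ and every square $\square$:

1. $\alpha(w)=0$ whenever $\iota_sw\in\square$ and $\vartheta(\iota_sw)\in Z(3r)$;
2. the polynomial $\sum_{\iota_sw\in\square}\alpha(w)e_{\iota_sw}$ vanishes to order $p=\lceil100rK\rceil$ on $Z$.

By (14), the points of $\vartheta(\square)$ are $c/K$-separated. So the first requirement imposes at most $C\nu K^2$ linear conditions per square. The second imposes at most $p^2$ conditions for a point and $pK$ for a circle, which is again at most $C\nu K^2$. Hence, for $c_3$ small,
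$$\mathrm{codim}\,\mathcal E\le Cm\nu K^4\le|\mathcal D|^2/4.\tag{17}$$

The polynomial in condition 2 has the form $e_{k_0}q$, where $k_0\in\square$ and $q$ has frequencies of length at most $\sqrt2K$. By Taylor's formula, the derivatives of $q$ of order at most $3$ are bounded on $Z(2r)$ by
$$CK^4\|\alpha\|\frac{(18rK)^{p-3}}{(p-3)!}\le CK^4e^{-rK}\|\alpha\|.$$
Summing over squares, we get for all $\alpha\in\mathcal E$ and all $s$,
$$\Big\|\sum_w\alpha(w)e_{\iota_sw}\Big\|_{C^3(Z(2r))}\le K^Ce^{-rK}\|\alpha\|.\tag{18}$$

**Satisfying all constraints at once.** The following count is that of [MFG]. Let $V_j\subset(\mathbb C^{\mathcal D})^{\otimes j}$ consist of the tensors all of whose slices in two adjacent variables lie in $\mathcal E$. Put $v_j=\dim V_j$, so that $v_0=1$ and $v_1=|\mathcal D|$. Inside $V_{j-1}\otimes\mathbb C^{\mathcal D^2}$ we have
$$V_{j+1}=(V_j\otimes\mathbb C^{\mathcal D})\cap(V_{j-1}\otimes\mathcal E).$$
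By (17), $v_{j+1}\ge|\mathcal D|v_j-\frac14|\mathcal D|^2v_{j-1}$. Induction gives $v_{j+1}\ge\frac12|\mathcal D|v_j>0$ for all $j$.

For each $l\ge1$, choose a unit vector in $V_{2l+1}$. View it as a sequence $(c_k)$ indexed by the vectors $k=\sum_{|i|\le l}A^{im}k_i$. It satisfies the support condition of Lemma 6.1 with $n=lm$.

**The mass estimate.** Choose a smooth $f$ with $1_{\overline{Z(r)}}\le f\le1_{Z(2r)}$ and $\|f\|_{C^3}\le Cr^{-3}$. Write a time $-n<t\le n$ as $t=-im-s$, with $-l\le i<l$ and $0\le s<m$. Then
$$A^tk=\iota_s(k_i,k_{i+1})+b,\qquad b=\sum_{j\ne i,i+1}A^{(j-i)m-s}k_j .$$
The vector $b$ determines the digits $k_j$ with $j\ne i,i+1$. Let $\alpha_b\in\mathcal E$ be the corresponding slice of $(c_k)$, so that $\sum_b\|\alpha_b\|^2=1$.

Apply the upper bound in (14), using unstable components for $j<i$ and stable components for $j>i+1$. It gives $\mathrm{dist}(\vartheta(b),0)\le C/K<r$. By condition 1,
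$$f(\vartheta(A^tk))=0\quad\text{whenever }c_k\ne0.$$

Next, $\sum_kc_ke_{A^tk}=\sum_be_bP_b$, where $P_b=\sum_w\alpha_b(w)e_{\iota_sw}$. Integrating by parts three times and using (18),
$$\Big|\int fP_b\overline{P_{b'}}\,e_{b-b'}\,dz\Big|\le K^Ce^{-2rK}\frac{\|\alpha_b\|\|\alpha_{b'}\|}{(1+|b-b'|)^3}.$$
Schur's test on $\mathbb Z^2$ gives $\int f\,|\sum_kc_ke_{A^tk}|^2dz\le K^Ce^{-2rK}\le e^{-\sqrt K}$.

Thus $\int f\,d\rho_n\le e^{-\sqrt K}$ for every $l$. Pass to a weak limit and apply Lemma 6.1. Some semiclassical measure satisfies
$$\mu\big(\overline{Z(r)}\big)\le e^{-\sqrt K}\le\exp(-e^{c/\nu}).\qquad∎$$

### 6.4. Proof of Theorem 3

Fix $m$ so large that $\Lambda^m>2$ and $\pm(1,0)\in\mathcal D$. Put $q_i=A^{im}(1,0)$. By §6.2, the $q_i$ satisfy no nontrivial linear relation with coefficients in $\{0,\pm1,\pm2\}$. Define $(c_k)$ by
$$\sum_kc_ke_k=\prod_{|i|\le l}\frac{1+e_{q_i}}{\sqrt2},\qquad n=lm.$$
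Along a subsequence, the two parts of (15) converge to measures $\rho'$ and $\rho''$. We show that both are singular.

The measure $\rho'$ is supported on $\bigcup_{0\le s<m}A^{-s}\mathcal K$, where
$$\mathcal K=\Big\{\sum_{i\in\mathbb Z}\epsilon_i\vartheta(q_i):\epsilon_i\in\{0,1\}\Big\}.$$
By (14), $\mathcal K$ is compact, and for each $j$ it is covered by $2^{2j+1}$ balls of radius $C\Lambda^{-jm}$. So it has Lebesgue measure zero.

The measure $\rho''$ equals $\frac1{2m}\sum_{0\le s<m}(A^{-s})_*\rho_0$, where $\rho_0$ is the Riesz product $\prod_{i\in\mathbb Z}(1+\mathrm{Re}\,e_{q_i})$. We recall the classical proof that it is singular. We have
$$\int e_{q_i}d\rho_0=\tfrac12,\qquad\int e_{q_i}\overline{e_{q_j}}\,d\rho_0=\tfrac14\quad(i\ne j).$$
Hence $\frac1j\sum_{i=1}^je_{q_i}$ tends to $\frac12$ in $L^2(\rho_0)$ and to $0$ in $L^2(dz)$. Along a subsequence both limits hold almost everywhere, so $\rho_0\perp dz$.

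Therefore $\rho=\rho'+\rho''$ is carried by a Borel set of Lebesgue measure zero. By Lemma 6.1, $\rho=\int\mu\,d\mathbb P(\mu)$, and $\mathbb P$-almost every $\mu$ is a semiclassical measure carried by the same set. ∎
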